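# Self-gravitating massive waves near null and timelike infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small solutions of the Einstein–Klein–Gordon equations with polyhomogeneous initial data have complete asymptotic expansions on the octagonal compactification of spacetime. The metric is a polyhomogeneous tensor plus a series in the even harmonics of a single phase $\tau+\Theta\log\tau$. The scalar field is a series in the odd harmonics. Every oscillating term vanishes to infinite order at null infinity. This extends Sussman's linear theorem to the self-gravitating problem, and the Hintz–Vasy polyhomogeneity theorem to massive matter. The argument includes a new proof of global existence, in which one smallness assumption gives almost sharp decay for derivatives of all orders.

## 1. Introduction

This paper concerns the behavior at infinity of solutions of the Einstein–Klein–Gordon system
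$$
\operatorname{Ric}(g)=d\phi\otimes d\phi+\tfrac12\phi^2g,\qquad \square_g\phi+\phi=0 \tag{1.1}
$$
in $3+1$ dimensions. The Minkowski metric is $m=-dt^2+dx^2$, and $\square=\partial_t^2-\Delta$. We write $r=|x|$ and $\omega=x/r$. A smooth solution $(\bar g,k,\phi^{(0)},\phi^{(1)})$ of the constraint equations on $\mathbb R^3$ is called *admissible* if:

- the Cauchy data $\phi^{(0)},\phi^{(1)}$ of the scalar field are Schwartz;
- for $r\ge1$, we have $\bar g_{ij}=\delta_{ij}+r^{-1}\bar g^{(1)}_{ij}(\omega)+\bar g'_{ij}$ and $k_{ij}=r^{-2}k^{(1)}_{ij}(\omega)+k'_{ij}$, where $\bar g',k'$ are symbols of orders $-1-\sigma$, $-2-\sigma$ for some $\sigma\in(0,1/2]$;
- $\bar g',k'$ are polyhomogeneous, that is, they have complete expansions in real powers of $r$ and powers of $\log r$.

Let $\varepsilon_j$ be the sum of the seminorms of order at most $j$ of $\bar g^{(1)},k^{(1)},\bar g',k',\phi^{(0)},\phi^{(1)}$, together with the $C^j$ norms of $\bar g_{ij}-\delta_{ij}$ and $k$ on $r\le1$. The data are *small* if $\varepsilon_{j_0}\le\varepsilon_*$, where $j_0$ and $\varepsilon_*>0$ depend only on $\sigma$.

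**Remark 1.1** (Examples)**.** The leading terms of the data may depend on $\omega$, so the data need not be Schwarzschildean. For a simple example with matter, take a small $f\in C_c^\infty$ and solve $-8\Delta\psi=f^2$ with $\psi\to1$. Then $(\psi^4dx^2,0,0,\psi^{-5/2}f)$ is admissible.

We first give a version of our result that needs no compactification. Put $u=t-r$. For $t>r$, put $\tau=\sqrt{t^2-r^2}$ and $y=(t,x)/\tau\in\mathbb H^3$.

**Theorem 1.** *Small admissible data have a development with coordinates $(t,x)\in[0,\infty)\times\mathbb R^3$ in which the following hold.*

*(a) The field $\phi$ is Schwartz in every region $u\le C$. The metric has complete expansions in powers of $r$ and $\log r$ at spacelike infinity, and at null infinity for fixed $(u,\omega)$.*

*(b) There is a real $\Theta\in C^\infty(\mathbb H^3)$ such that, with $\Phi=\tau+\Theta(y)\log\tau$, as $\tau\to\infty$,*
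$$
g-m\sim\sum_{n\text{ even}}\sum_{a,j}e^{in\Phi}\tau^{-a}(\log\tau)^jg_{n,a,j}(y),\qquad
\phi\sim\sum_{n\text{ odd}}\sum_{a,j}e^{in\Phi}\tau^{-a}(\log\tau)^j\phi_{n,a,j}(y).
$$
*Here $a\ge\max(1,3|n|/2)$. The coefficients with $n\ne0$ decay rapidly at $\partial\mathbb H^3$.*

*(c) The gravitational news $\lim_{r\to\infty}r\partial_t\hat g$, where $\hat g$ is the angular part of $g-m$, has complete expansions in powers of $|u|$ and $\log|u|$ as $u\to\pm\infty$. No oscillation appears in them at any order.*

*(d) There is a Schwartz function $A_\infty$ on $\mathbb H^3$, not identically zero unless $\phi\equiv0$, such that the scalar curvature is*
$$
\tau^{-3}\big(\tfrac12|A_\infty|^2-\tfrac32\operatorname{Re}(A_\infty^2e^{2i\Phi})\big)+o(\tau^{-3}).
$$

### 1.1. Limitations of earlier work

For the constant-coefficient Klein–Gordon equation, the complete expansion is in Hörmander's book [Hö97, §7.2]. Sussman [Su23] obtained it for the linear equation on short-range perturbations of Minkowski space; see also Molodyk [Mo26]. Metrics solving (1.1) are outside that class. They are long-range and radiative, and by Theorem 1(d) they oscillate.

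In vacuum, Hintz and Vasy [HV20] proved polyhomogeneity of the metric for small data that are Schwarzschildean to leading order. Kadar and Kehrberger [KK25] treat polyhomogeneity for quasilinear waves near spacelike infinity. These arguments commute with the scaling vector field, under which a massive field loses decay at timelike infinity.

Global stability of Minkowski space for (1.1) is due to LeFloch–Ma [LM18, LM22], Wang [Wa20], and Ionescu–Pausader [IP22]. These works control a fixed number of vector fields, and the known asymptotics are of leading order:

- [IP22] proves modified scattering.
- Chen and Lindblad [CL23] find the logarithmic phase and the homogeneous interior limit for a model system.
- Ma, Wu and Zhang [MWZ26] find the leading profile of the trace of the metric for (1.1), with data that are Schwarzschild outside a compact set.

To our knowledge, no expansion to all orders was known for the Cauchy problem for (1.1), or for its model systems.

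### 1.2. The octagonal compactification

Let $\mathbb O$ be the radial compactification of $\mathbb R^{1,3}$ with null infinity blown up, as in [HV20, Su23]. We work in $t\ge0$; the past follows by time reversal. Put
$$
\lambda=(1+t^2+r^2)^{1/2},\qquad q=(1+u^2)^{1/2},\qquad \rho=q/\lambda .
$$
The faces at infinity are spacelike infinity $\mathrm{Sf}$, null infinity $\mathrm{nFf}$, and timelike infinity $\mathrm{Ff}$. The function $q^{-1}$ defines $\mathrm{Sf}$ and $\mathrm{Ff}$, and $\rho$ defines $\mathrm{nFf}$. (Sussman uses $\rho^{1/2}$, which gives the same polyhomogeneous functions.)

A conormal function is polyhomogeneous on $\mathbb O$ if it has a complete expansion at each face, with conormal coefficients and remainders. It then has joint expansions at the corners [Me96, Ch. 4].

**Theorem 2.** *In the setting of Theorem 1,*
$$
g=m+g_0+\sum_{n\text{ even},\,n\neq0}e^{in\Phi}g_n,\qquad \phi=\phi_0+\sum_{n\text{ odd}}e^{in\Phi}\phi_n ,
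$$
*where:*

*(a) $g_0$ is polyhomogeneous on $\mathbb O$ and is $O(\lambda^{-1+\delta})$ for all $\delta>0$, and $\phi_0$ is Schwartz.*

*(b) For $n\ne0$, the amplitudes $g_n,\phi_n$ are polyhomogeneous on $\mathbb O$ and supported in $u\ge1$. They vanish to infinite order at $\mathrm{nFf}$, and their expansions at $\mathrm{Ff}$ begin at order at least $3|n|/2$.*

*(c) The sums are locally finite and asymptotic. The sum over $|n|\ge N$, and its derivatives along any number of Poincaré vector fields, are $O(\lambda^{-3N/2+\delta}\rho^{N'})$ for all $\delta>0$ and $N'$.*

*(d) The exponents of $g_n$ and $\tau^{3/2}\phi_n$ lie in the additive group $\mathbb G$ generated by $1$ and the exponents of the data. In particular, they are integers if those of the data are.*

The coordinates differ from the harmonic coordinates of [IP22] by an explicit logarithmic shift of time near the light cone. We do not try to determine minimal index sets.

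### 1.3. Summary of methods

There are two main difficulties. First, the usual estimates lose $t^{C_k\varepsilon}$ at the $k$th derivative, whereas we need every $k$ for fixed data. Second, the coupling at timelike infinity is critical in both directions. An error in $\phi$ produces an error of the same relative order in $g$, and conversely.

The second difficulty is resolved by the observation that the modulus of the complex amplitude of $\phi$ satisfies an equation with one more order of decay, and that only the modulus drives the non-oscillating part of the metric. At leading order this mechanism is in [IP22, CL23]. We use it as an iteration.

In §3 the iteration exchanges a fixed number of derivatives for a fixed power of decay. In §4 we prove a crude energy estimate that loses a much smaller power per derivative. Together these resolve the first difficulty. In §5 the same iteration produces the expansion at $\mathrm{Ff}$, after those at $\mathrm{Sf}$ and $\mathrm{nFf}$.

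We borrow several further ideas:

- playing low-order decay against high-order energy [Kl80, HV20];
- the weak null structure and the exterior weight of [LR10], and the ghost weight of [Al01];
- logarithmically corrected coordinates [Li17, HV20];
- the ordinary differential equation along timelike rays [Kl85, LM18];
- the recovery of missing derivatives from the wave equation [KS96].

Apart from local existence theory, the form (2.5) of the reduced equations, and standard facts about polyhomogeneous functions, the proof is self-contained.

### Index of notation

- $z=(t,x)$, $v=t+r$, and $\gamma=t/\tau$. Indices are raised and lowered with $m$.
- $\mathcal N=\{r\ge(1+t)/2\}$, $\mathcal E=\{u\le-1\}$, $\mathcal I=\{u\ge1\}$, and $\mathcal Z=\{v\ge8q\}$. Off $\mathcal N$, $q\approx\lambda$. On $\mathcal I$, $\lambda\approx\gamma\tau$ and $q\approx\tau/\gamma$.
- $\Gamma$ is the family consisting of the translations $\partial_a$ and the Lorentz fields $Z_{ab}=z_a\partial_b-z_b\partial_a$, and $\Gamma^I$ is a word in it. The scaling field is $S=z^a\partial_a$.
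- For a weight $w=\lambda^aq^{a'}$, $\mathcal O(w)$ is the space of functions with $|\Gamma^If|\le C_{I,\delta}\,w\lambda^\delta$ for all $I$ and $\delta>0$. The conormal space $\mathcal A(w)$ is defined in the same way, using words in $\Gamma\cup\{S\}$.
- $\chi(s)$ is a cutoff equal to $0$ for $s\le2$ and to $1$ for $s\ge3$. The function $\chi(u)$ is understood to be smoothed near $r=0$.

## 2. The equations on $\mathbb O$

### 2.1. Vector fields

On $\mathcal N$ we use the coordinates $(u,v,\omega)$ and the fields
$$
L=2\partial_v,\qquad \bar\partial_a=\partial_a-(\partial_au)\partial_t,\qquad R=r\partial_t+t\partial_r=v\partial_v-u\partial_u,\qquad V=v\partial_v=\tfrac12(S+R).
$$
There $\Gamma$ may be replaced by the family $\{\partial_u,\partial_v,Z_{ij},R\}$, since the transition coefficients are polynomials in $\omega$, $t/r$, $1/r$. Let $\mathcal C=\sum_iZ_{0i}^2-\sum_{i<j}Z_{ij}^2$. Then
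$$
uv\,\square=S^2+2S-\mathcal C,\qquad r\square\psi=(4\partial_u\partial_v-r^{-2}\Delta_\omega)(r\psi),\qquad \square S=(S+2)\square. \tag{2.1}
$$
Substituting $\partial_t=r^{-1}(R-t\partial_r)$ gives
$$
\square=(uv/r^2)\,\partial_r^2+\mathcal A(\lambda^{-1})\Gamma^{\le2}\quad\text{on }\mathcal N. \tag{2.2}
$$
From $2u\partial_u=S-R$ and $2v\partial_v=S+R$, and from $(z\cdot z)\partial_a=z_aS-z^bZ_{ab}$ off $\mathcal N$, we obtain
$$
\partial_a\in\mathcal A(q^{-1})\{\Gamma,S\},\qquad \bar\partial_a\in\mathcal A(\lambda^{-1})\{\Gamma,S\}\ \text{on }\mathcal N,\qquad S\in\mathcal A(q)\Gamma. \tag{2.3}
$$
The coefficients can be taken polyhomogeneous with integer exponents.

### 2.2. The flat wave operator

**Lemma 2.1.** *(a) Let $s\in\{0,1/2\}$. If $\psi\in\mathcal O(w)$ and $q\lambda\square\psi\in\mathcal O(wq^{2s})$, then $S^j\psi\in\mathcal O(wq^{js})$ for $j=1,2$. The bounds at order $k$ use those for $\psi$ up to order $k+2$, at earlier times only.*

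*(b) On a region invariant under the dilations $z\mapsto\Lambda z$, $\Lambda\ge1$, we have $\mathcal O(w)\cap\mathcal A(w')\subset\mathcal A(w)$ for all weights $w,w'$.*

*Proof.* For (a), apply
$$
|f'(0)|\lesssim l^{-1}\sup_{[-l,0]}|f|+l\sup_{[-l,0]}|f''+2f'|\qquad(0<l\le1)
$$
to $f(s')=\Gamma^I\psi(e^{s'}z)$ with $l=q^{-s}$, and use (2.1). For (b), interpolate between the $C^0$ and $C^N$ norms of the same function on $[0,1]$, and let $N\to\infty$. ∎

We say that $\psi$ has *data of order* $\alpha$ if $|\psi|+\lambda|\partial\psi|\lesssim\lambda^{-1-\alpha}$ at $t=0$.

**Lemma 2.2.** *Let $a,\alpha\ge0$ and $\delta>0$.*

*(a) If $|\square\psi|\lesssim\lambda^{a-2}q^{-1}$ and the data have order $0$, then $|\psi|\lesssim\lambda^{a-1+\delta}$.*

*(b) If $|\square\psi|\lesssim\lambda^{a-2}q^{-1-\alpha}$ on $\mathcal E$ and the data have order $\alpha$, then $|\psi|\lesssim\lambda^{a-1+\delta}q^{-\alpha}$ on $\mathcal E$.*

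*(c) If $|\square\psi|\lesssim\lambda^{-2-\alpha}q^{-1}$ and the data vanish, then $|\psi|\lesssim\lambda^{-1+\delta}q^{-\alpha}$.*

*(d) If $|\square\psi|\lesssim\lambda^{-3}+\lambda^{-2}q^{-1-\delta}$ and the data have order $0$, then $|\psi|\lesssim q^{-1}$ on $\mathcal I$.*

*Proof.* The forward fundamental solution is positive. A source with radial majorant $\bar F$ therefore contributes at most
$$
\frac1{4r}\int_{|u|}^v\int_{-v'}^u r'\bar F(u',v')\,du'\,dv'.
$$
In (a), the inner integral is $O(\langle v'\rangle^{a-1}\log(2+v'))$. The result follows because $v-|u|\le2r$, and $\langle v'\rangle\approx\lambda$ when $r\ll\lambda$. In (b) we have $q'\ge q$ on the domain of integration, and in (c) we have $\lambda'\gtrsim q$, so a factor $q^{-\alpha}$ comes out. In (d), the inner integral is $O(\langle v'\rangle^{-1})$.

By Kirchhoff's formula, data of order $\alpha$ contribute
$$
O\Big(\lambda^{-1}q^{-\alpha}+r^{-1}\int_{|u|}^v\langle s\rangle^{-1-\alpha}ds\Big),
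$$
which obeys the stated bounds. ∎

Since $\Gamma$ commutes with $\square$, these bounds apply to $\Gamma$-derivatives. By (2.1) they also apply to $S$-derivatives, when the source is conormal.

### 2.3. The reduced equations

Let $X^\mu$ be harmonic coordinates, with initial lapse $1$ and shift $0$. Put $D_\mu=\partial/\partial X^\mu$ and $h_{\mu\nu}=g(D_\mu,D_\nu)-m_{\mu\nu}$. Then (1.1) becomes
$$
-g^{\alpha\beta}D_\alpha D_\beta h=-F(h)(Dh,Dh)+\Sigma,\qquad g^{\alpha\beta}D_\alpha D_\beta\phi=\phi, \tag{2.4}
$$
where $\Sigma_{\mu\nu}=2D_\mu\phi D_\nu\phi+g_{\mu\nu}\phi^2$. By [LR10, Proposition 3.1],
$$
F_{\mu\nu}=P(D_\mu h,D_\nu h)+Q_{\mu\nu}+O(h)(Dh,Dh),\qquad P(p,p')=\tfrac14\operatorname{tr}p\operatorname{tr}p'-\tfrac12p^{\alpha\beta}p'_{\alpha\beta}, \tag{2.5}
$$
where $Q$ is a combination of classical null forms in $Dh$.

For a symmetric tensor $p$, let $\Upsilon[p]_\nu=\partial^\mu p_{\mu\nu}-\frac12\partial_\nu\operatorname{tr}p$. Let $\hat p$ be the angular part of $p$. Let $p^\flat$ consist of $p_{LL}$, the angular part of $p(L,\cdot)$, and $\operatorname{tr}\hat p$.

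**Lemma 2.3.** *On $\mathcal N$, $\partial_tp^\flat$ is a linear combination of $\Upsilon[p]$ and $\bar\partial p$. Moreover, $P(p,p')+\frac12\hat p\cdot\hat p'$ is a sum of products each containing $p^\flat$ or $p'^\flat$. The coefficients are polynomials in $\omega$.*

*Proof.* Modulo $\bar\partial p$, we have $\Upsilon[p]_\nu=-\partial_tp_{L\nu}-\frac12\partial_\nu u\,\partial_t\operatorname{tr}p$. Contract this with $L$, with angular vectors, and with $\underline L=2\partial_u$, using $\operatorname{tr}p=-p_{L\underline L}+\operatorname{tr}\hat p$. For the second claim, expand $P$ in this frame. The two contributions to $p_{L\underline L}p'_{L\underline L}$ cancel. ∎

We now straighten the light cones. The Cauchy data of $h$ are polyhomogeneous, with leading terms homogeneous of degrees $-1$ and $-2$. Let $h^0$ solve $\square h^0=0$ with these leading terms, multiplied by $\chi(3r)$, as data. Then $h^0\in\mathcal A(\lambda^{-1})$ by Lemma 2.2, and $h^0$ is homogeneous of degree $-1$ on $\mathcal E$.

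The harmonic gauge condition and its time derivative vanish initially, by the constraints. Their leading terms are the data of $\Upsilon[h^0]$ in $r\ge1$. Hence $\Upsilon[h^0]=0$ on $\mathcal E$, and Lemma 2.3 gives $\partial h^0_{LL}\in\mathcal A(\lambda^{-2})$ there.

Thus $rh^0_{LL}$ is a function of $(|u|/r,\omega)$ whose derivative in the first variable is integrable at $0$. So there is a smooth function $M(\omega)$ with
$$
h^0_{LL}-4M/r\in\mathcal A(\rho/\lambda)\quad\text{on }\mathcal E. \tag{2.6}
$$
Let $\chi_0$ be smooth on the radial compactification, supported in $\{t\ge2,\ t/2\le r\le2t\}$, and equal to $1$ near null infinity. Our coordinates are defined by
$$
X^0=t+\ell,\qquad X^i=x^i,\qquad \ell=2M(\omega)\chi_0\log\lambda .
$$
We keep the components $h_{\mu\nu}$ as unknowns, regarded as functions of $z$. We have $D_\mu=\partial_\mu+\theta_\mu\partial_t$ with $\theta_\mu=-\partial_\mu\ell/(1+\partial_t\ell)$. Here $\theta\in\mathcal A(\lambda^{-1})$ and $\partial\theta\in\mathcal A(\lambda^{-2})$. Equations (2.4) become
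$$
\square h=H^{ab}\partial_a\partial_bh+B\partial_th-F+\Sigma,\qquad (\square+1)\phi=H^{ab}\partial_a\partial_b\phi+B\partial_t\phi. \tag{2.7}
$$
Here $B=g^{\mu\nu}D_\mu\theta_\nu$, and $H$ is a smooth function of $(h,\theta)$ with linear part $-h^{ab}+\theta^a\delta_0^b+\theta^b\delta^a_0$. The gauge condition has the form
$$
\Upsilon[h]=O(h,\theta)\,\partial h. \tag{2.8}
$$
Put $H^{uu}=H^{ab}\partial_au\,\partial_bu$. Since $2L\ell=4M/r+\mathcal A(\rho/\lambda)$ on $\mathcal N$,
$$
H^{uu}=-(h_{LL}-4M/r)+\mathcal A(\rho/\lambda)+O\big((h,\theta)^2\big). \tag{2.9}
$$
Finally, (2.5), (2.8) and Lemma 2.3 show that, on $\mathcal N$,
$$
\square h=H^{uu}\partial_t^2h+\tfrac12|\partial_t\hat h|^2\,du\otimes du+\Sigma+\text{good terms}. \tag{2.10}
$$
The *good terms* are $(h,\theta)\bar\partial\partial h$, $\bar\partial h\,\partial h$, $\partial\theta\,\partial h$ and $(h,\theta)\partial h\,\partial h$, multiplied by smooth functions of $(\omega,h,\theta)$.

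### 2.4. Hyperbolic coordinates

On $\mathcal I$ we have $\partial_a=-y_a\partial_\tau+\tau^{-1}y^bZ_{ab}$. Put
$$
f=\tau^{3/2}\phi,\qquad \kappa=H^{ab}y_ay_b,\qquad \varpi=1+\kappa/2,\qquad A=(\partial_\tau+i\varpi)f .
$$
Assign order $0$ to $y$ and $\Gamma^If$. Assign order $1$ to $\tau^{-1}$, $\Gamma^Ih$, $\Gamma^IH$, $\Gamma^I\theta$, and order $2$ to $\Gamma^I\partial H$, $\Gamma^IB$. We write $\mathrm{Err}_j$ for a finite sum of products of these quantities, each product having order at least $j$ and containing a factor $\Gamma^If$.

**Lemma 2.4.** *Let $\nu=-\frac14\tau^{-3}\operatorname{Re}(A^2)(y\otimes y-m/2)$. Then*
$$
(\partial_\tau-i\varpi)A=\mathrm{Err}_2,\qquad \partial_\tau|A|^2=\mathrm{Err}_2, \tag{2.11}
$$
$$
\Sigma=\tau^{-3}|A|^2(y\otimes y+m/2)+\square\nu+\mathrm{Err}_4. \tag{2.12}
$$
*If a source $F'$ is added to the equation for $\phi$, the first identity acquires the term $(1+\kappa)\tau^{3/2}F'$.*

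*Proof.* We have $\tau^{3/2}\square\phi=\partial_\tau^2f-\tau^{-2}(\mathcal C+\frac34)f$. So (2.7) reads $\partial_\tau^2f+f=\kappa\partial_\tau^2f+\mathrm{Err}_2$. Substituting this identity into its own right side gives $\partial_\tau^2f+\varpi^2f=\mathrm{Err}_2$. Since $\partial_\tau\varpi$ has order $2$ and $\varpi$ is real, (2.11) follows. The same substitution gives the statement about $F'$.

Next,
$$
\Sigma=\tau^{-3}\big(2(\partial_\tau f)^2y\otimes y+f^2m\big)+\mathrm{Err}_4,\qquad \partial_\tau f=\operatorname{Re}A,\qquad f=\operatorname{Im}A-\kappa f/2 .
$$
Also $\partial_\tau A=iA+\mathrm{Err}_1$, so $\square\nu=-4\nu+\mathrm{Err}_4$. These identities give (2.12). ∎

## 3. Trading regularity for decay

In this section, $(h,\phi)$ is a smooth solution of (2.7)–(2.8) on $0\le t\le T\le\infty$, with $|h|,|\theta|\le1/10$ and with $\phi$ Schwartz at each time.

Fix $c=\sigma/4$. For $\eta>0$ and $\beta\in[0,\infty]$, let $\mu_\beta(j)=\max(0,\eta j-\beta)$. Let $\mathcal O^k_\beta(w)$ be the space defined by
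$$
|\Gamma^If|\lesssim w\lambda^{\mu_\beta(|I|)},\qquad |I|\le k .
$$
Since $\mu_\beta$ is superadditive, the product of $\mathcal O^k_\beta(w)$ and $\mathcal O^k_\beta(w')$ lies in $\mathcal O^k_\beta(ww')$. Also, $\Gamma$ maps $\mathcal O_\beta^k(w)$ to $\mathcal O^{k-1}_\beta(w\lambda^\eta)$.

We write $f\prec w$ if $f\in\mathcal O_\beta^{k-C}(w\lambda^{C\eta})$ for a constant $C$ independent of $k,\beta,\eta$.

**Proposition 3.1.** *There exist $k_0$ and $\eta_0>0$, depending only on $\sigma$, with the following property. Suppose that $\eta\le\eta_0$, $k\ge k_0+2$, and*
$$
h\in\mathcal O^k_\beta(\lambda^{-1+\eta}),\qquad\phi\in\mathcal O^k_\beta(\lambda^{-3/2+\eta}).
$$
*Then, for every $\delta>0$,*
$$
h\in\mathcal O^{k-k_0}_{\beta+c}(\lambda^{-1+\delta}),\qquad \phi\in\mathcal O^{k-k_0}_{\beta+c}(\lambda^{-3/2+\delta}). \tag{3.1}
$$
*In addition, with null components and $\bar\partial$ taken on $\mathcal N$,*
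$$
\partial^jh\prec\lambda^{-1}q^{-j}\ (j\le2),\quad \bar\partial h,\ \partial_th^\flat\prec\lambda^{-2},\quad\bar\partial\partial h\prec\lambda^{-2}q^{-1},\quad H^{uu}\prec\lambda^{-1}\rho^{2c}, \tag{3.2}
$$
$$
|\partial_t\hat h|\lesssim\lambda^{-1},\qquad|\partial^{\le2}\phi|\lesssim\lambda^{-3/2},\qquad |h|\lesssim q^{-1}\text{ on }\mathcal I. \tag{3.3}
$$
*The constants are independent of $T$. They tend to zero with the constants in the hypothesis and finitely many $\varepsilon_j$.*

*Proof.* Write $\mathcal O_+(w)=\mathcal O^{k-C}_{\beta+c}(w)$ and $\mu_+=\mu_{\beta+c}$. For $\eta_0$ small,
$$
f\prec w\lambda^{-2c}\implies f\in\mathcal O_+(w\lambda^{-c/2}). \tag{3.4}
$$
Below, $N$ is a large absolute constant, which may decrease from line to line. Every bound is at least linear in the constants of the hypothesis and in the data, which gives the last assertion of the proposition.

*Step 1: derivatives of $h$.* By (2.7), $\square h\prec\lambda^{-2}$. Lemma 2.1(a) with $s=1/2$, together with (2.3), gives $\partial h\prec\lambda^{-1}q^{-1/2}$ and $\partial^2h\prec\lambda^{-1}q^{-1}$. Hence $\square h\prec\lambda^{-2}q^{-1}$. The same lemma with $s=0$ now gives $Sh,S^2h\prec\lambda^{-1}$. By (2.3), (2.8) and Lemma 2.3, all the bounds in (3.2) but the last follow.

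*Step 2: the scalar field near and outside the cone.* By (2.2) and (2.7), $\phi\prec w$ implies $\phi\prec w\rho$. Thus $\phi\prec\lambda^{-3/2}\rho^N$.

Next, suppose that $\phi\prec\lambda^{-a}$ on $\mathcal E$. The same two equations give
$$
\big|\Gamma^I\phi-(1-t^2/r^2)\partial_r^2\Gamma^I\phi\big|\lesssim r^{-a-1+C\eta+\mu_\beta(|I|)}\quad\text{on }\mathcal E .
$$
For large $r$, a multiple of the right side is a supersolution. The boundary value at $r=t+1$ is controlled by the bound $\phi\prec\lambda^{-3/2}\rho^N$, and $\phi$ decays rapidly as $r\to\infty$. The maximum principle in $r$ gives $\phi\prec\lambda^{-a-1}$ on $\mathcal E$. Iterating,
$$
\phi\prec\lambda^{-N}\ \text{on }\{u\le3\},\qquad f,A\prec\gamma^{-N}\ \text{ and }\ \mathrm{Err}_j\prec\tau^{-j}\gamma^{-N}\ \text{on }\mathcal I. \tag{3.5}
$$

*Step 3: the light cones.* On $\mathcal E$ we now have $\square h\prec\lambda^{-2}q^{-2}$. Lemma 2.2(b) gives $h-h^0\prec\lambda^{-1}q^{-\sigma}$ there.

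Let $W=h_{LL}-4M/r$. By (2.6), $W\prec\lambda^{-1-\sigma/2}$ on the hypersurface $r=t+\langle t\rangle^{1/2}$. By Step 1, $\partial W\prec\lambda^{-2}$ on $\mathcal N$. Integrating in $r$ from that hypersurface gives
$$
W\prec\lambda^{-1-\sigma/2}+(q+\lambda^{1/2})\lambda^{-2}\lesssim\lambda^{-1}\rho^{2c}
$$
for $r\le2t+2$. For larger $r$ we have $\rho\approx1$, and the bound is trivial. Now (2.9) completes the proof of (3.2). It follows that $H^{uu}\partial_t^2h$ and the good terms in (2.10) are $\prec\lambda^{-2-2c}q^{-1}$.

*Step 4: the angular components.* The angular part of $du\otimes du$ vanishes. So (2.1) and (2.10) give
$$
\partial_v\partial_u(r\hat h)\prec\lambda^{-2}+\lambda^{-1-2c}q^{-1}\lesssim\lambda^{-1-2c}q^{-2/3}.
$$
Integrate in $v$ from $\partial\mathcal N$, where $q\approx\lambda$ and hence $\partial_u(r\hat h)\prec q^{-2/3}\lambda^{-1/3}$. This can be done after differentiating, because $[\partial_v,R]=\partial_v$ and the other generators commute with $\partial_v$. By (3.4),
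$$
\partial_t\hat h\in\mathcal O_+(\lambda^{-1}q^{-2/3}).
$$

*Step 5: the metric.* By (2.11) and (3.5), $S|A|^2\prec\tau^{-1}\gamma^{-N}$. On $u=1$ we have $\lambda\approx\gamma^2$, so $|A|^2\prec\gamma^{-5}\lambda^{-1}$ there. Note that $\Gamma^IS=(S+j)\Gamma^I$, where $j\ge0$ is the number of translations in $I$. Integration along rays and (3.4) give $|A|^2\in\mathcal O_+(\gamma^{-5})$.

Combine this with (2.10), (2.12), (3.5) and Steps 3 and 4. Off $\mathcal N$, all terms other than $\Sigma$ are $\prec\lambda^{-4}$. We obtain
$$
\square\big(h-\chi(u)\nu\big)\in\mathcal O_+\big(\lambda^{-3}+\lambda^{-2}q^{-1-c/2}\big).
$$
Since $\nu\prec\lambda^{-3}$, parts (a) and (d) of Lemma 2.2 give the bounds for $h$ in (3.1) and (3.3). In particular, $H\in\mathcal O_+(\lambda^{-1+\delta})$.

*Step 6: the scalar field.* By (3.5), it suffices to work on $\mathcal I$. Put
$$
\mathsf a_I=\gamma^{3/2}\big|(\partial_\tau+i\varpi)(\tau^{3/2}\Gamma^I\phi)\big|.
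$$
The function $\Gamma^I\phi$ solves the equation for $\phi$ with a source. This source consists of terms $(\Gamma^JH)\partial^2\Gamma^K\phi$ and $(\Gamma^JB)\partial\Gamma^K\phi$, with $|J|+|K|\le|I|$ and $|K|<|I|$.

If $J$ contains a translation, or if the coefficient is $B$, the coefficient has order $2$. In the remaining terms, $K$ has fewer Lorentz fields than $I$. Write $\partial K$ for the word $\partial\Gamma^K$. Then
$$
\gamma^{3/2}\tau^{3/2}|\partial^2\Gamma^K\phi|\lesssim\gamma\,\mathsf a_{\partial K}+\tau^{-1}\gamma^{-N}\lambda^{C\eta+\mu_\beta(|K|)} .
$$
Lemma 2.4, (3.5) and Step 5 therefore give
$$
\partial_\tau\mathsf a_I\lesssim\tau^{-3/2}\lambda^{\mu_+(|I|)}+\tau^{-1}\sum\lambda^{\delta+\mu_+(|J|)}\mathsf a_{\partial K},
$$
where the sum runs over the remaining terms. On $u=1$, we have $\mathsf a_I\lesssim\lambda^{\mu_+(|I|)}$ by (3.5).

Since $\beta+c\ge\eta$, we have $\mu_+(|J|)+\mu_+(|K|+1)\le\mu_+(|I|)$. Induction on the number $j$ of Lorentz fields in $I$ now gives $\mathsf a_I\lesssim\lambda^{\mu_+(|I|)+j\delta}$.

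Finally, $\lambda^{3/2}|\Gamma^I\phi|\lesssim\mathsf a_I+\gamma^{3/2}|\kappa\,\tau^{3/2}\Gamma^I\phi|$, and the last term is controlled by (3.4) and (3.5). Since $\delta$ is arbitrary, (3.1) follows. The case $j=0$ gives the bound for $\phi$ in (3.3), because $\mu_+(2)=0$. ∎

## 4. Global existence, with regularity of all orders

**Theorem 3.** *For small admissible data, the solution of (2.7) is global and solves (1.1). It satisfies $h\in\mathcal O(\lambda^{-1})$ and $\phi\in\mathcal O(\lambda^{-3/2})$. Polyhomogeneity of $\bar g',k'$ is not needed here.*

We use the following standard local theory [CO81, CB09]. A smooth solution exists and satisfies the gauge condition. It continues for as long as $h$ and $H$ stay small and the $C^2$ norm of $(h,\phi)$ stays bounded. On compact time intervals, $\phi$ is Schwartz, and $h^1:=h-h^0$ satisfies $|\partial^\alpha h^1|\lesssim\lambda^{-1-\sigma'-|\alpha|}$ for all $\sigma'<\sigma$.

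Fix $\eta=\min(\eta_0,c/4k_0)$ and $\eta_1=\eta/8$, and take $\delta_0\ll\sigma\eta_1$. In this section, $\delta$ denotes a positive multiple of $\delta_0$ by an absolute constant. Consider the hypothesis
$$
|\Gamma^Ih|\le K\lambda^{-1+\delta_0},\qquad|\Gamma^I\phi|\le K\lambda^{-3/2+\delta_0}\qquad(|I|\le n,\ 0\le t\le T). \tag{4.1}
$$
Apply Proposition 3.1 with $\beta=\infty$ and with $\delta_0$ in place of $\eta$. It shows that (4.1) implies (3.2) up to order $n-k_0$, with a loss $\lambda^\delta$.

Choose $K_*$ so small that, for small data, (4.1) with $n=k_0+2$ and $K=K_*$ implies $|h|,|H|\le1/10$ and (3.3) with constant $1$. We assume this low-order bound throughout §4.1.

### 4.1. The energy estimate

**Proposition 4.1.** *There is $\Lambda\ge1$, depending only on $\sigma$, with the following property. Suppose that (4.1) holds for some $K$ and some $n\ge4k_0+16$, and let $k=\lfloor3n/2\rfloor$. Then*
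$$
\lambda|\Gamma^Ih|+\lambda^{3/2}|\Gamma^I\phi|\le C_{n,K}\,\varepsilon\,\lambda^{\Lambda+\eta|I|/4}\qquad(|I|\le k-1),
$$
*where $\varepsilon=\varepsilon_j$ for some $j=j(n)$.*

*Proof.* Choose $\mathsf w=\mathsf w(r-t)$ with $\mathsf w\approx1+(r-t)_+^{1+\sigma}$ and $q^{-2}\mathsf w\lesssim\mathsf w'\lesssim q^{-1}\mathsf w$. Let $\|\cdot\|$ be the norm of $L^2(\mathsf w\,dx)$. The Cauchy–Schwarz inequality on $[r,\infty)$ gives the first inequality below, and the second follows from it:
$$
\|r\psi(t,r\,\cdot)\|^2_{L^2(\mathbb S^2)}\lesssim\frac q{\mathsf w}\|\partial\psi\|^2,\qquad
\|q^{-1}\lambda^{-\delta}\psi\|+\langle t\rangle^{1/2}\|\lambda^{-3/2}\psi\|\lesssim\|\partial\psi\|. \tag{4.2}
$$

*The basic inequality.* Suppose that $(\square+\mathsf m-H^{ab}\partial_a\partial_b)\psi=F'$, where $\mathsf m\in\{0,1\}$. Multiply by $\mathsf w\partial_t\psi$ and integrate. With an energy density $e\approx|\partial\psi|^2+\mathsf m\psi^2$,
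$$
\frac d{dt}\int\mathsf we+\frac12\int\mathsf w'(|\bar\partial\psi|^2+\mathsf m\psi^2)=\int\mathsf wF'\partial_t\psi+\int\mathsf w\,O(\mathsf e), \tag{4.3}
$$
where
$$
\mathsf e=\big(|\partial_tH^{uu}|+|\bar\partial H|+q^{-1}|H^{uu}|\big)|\partial\psi|^2+\big(|\partial H|+q^{-1}|H|\big)|\bar\partial\psi||\partial\psi| .
$$
By (3.2), $\mathsf e\lesssim\lambda^{-1-\delta}|\partial\psi|^2+\lambda^{-1+\delta}q^{-1}|\bar\partial\psi||\partial\psi|$. The second part is absorbed by the left side of (4.3), at the cost of $\lambda^{-2+2\delta}|\partial\psi|^2$.

*The commuted equations.* Let $d(I)$ count each translation in $I$ once and each Lorentz field twice. Put
$$
E_I^2=\|\partial\Gamma^Ih^1\|^2+\langle t\rangle^{-1}\|\partial^{\le1}\Gamma^I\phi\|^2,\qquad E^2=\sum_{|I|\le k}\langle t\rangle^{-2\eta_1d(I)}E_I^2 .
$$
Define $G$ like $E$, with $q^{-1}\bar\partial$ in place of $\partial$ and $\partial^{\le1}$. Initially, $E\lesssim\varepsilon$.

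Call a term in the equation for $\Gamma^Ih^1$ *negligible* if its norm is at most
$$
C_{n,K}\langle t\rangle^{\eta_1d(I)}\big(\langle t\rangle^{-1-\delta}E+\langle t\rangle^{-2/3}G+\varepsilon\big).
$$
For $\Gamma^I\phi$, allow an extra factor $\langle t\rangle^{1/2}$. We claim that the source in each equation is negligible, apart from terms of norm at most $C\langle t\rangle^{-1}E_I$ (times $\langle t\rangle^{1/2}$ for $\phi$), with $C$ independent of $n$ and $K$.

In each product, estimate pointwise all factors except one with the most derivatives. This is possible because $k/2+2\le n-k_0$. If the remaining factor is a derivative of $h^0$ or $\theta$, the product is $O(\varepsilon\lambda^{-2+\delta}q^{-2})$ in the equation for $h^1$, and $O(\varepsilon\lambda^{-5/2+\delta})$ in the equation for $\phi$. Both are negligible.

Otherwise, in the equation for $h^1$ the product is bounded by one of
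$$
\lambda^{-1+\delta}|\partial\Gamma^Jh^1|,\qquad\lambda^{-1+\delta}q^{-2}|\Gamma^Jh^1|,\qquad\lambda^{-3/2+\delta}|\partial^{\le1}\Gamma^J\phi|,
$$
and in the equation for $\phi$ by one of
$$
\lambda^{-1+\delta}|\partial\Gamma^J\phi|,\qquad\lambda^{-3/2+\delta}|\Gamma^Jh^1| .
$$
Here $|J|\le k$ and $d(J)\le d(I)$. By (4.2), such a term is negligible if $d(J)<d(I)$, because $\delta\ll\eta_1$. It is also negligible if it has an additional factor $\lambda^{-1+\delta}$, as do the terms involving $B$ and the cubic terms not included in (i) below. Four kinds of terms remain. Off $\mathcal N$, the first three are negligible because $q\approx\lambda$.

(i) *Terms $(\partial H^{ab})\partial_a\partial_b\Gamma^K\psi$,* where $\psi\in\{h^1,\phi\}$ and $K$ is $I$ with one translation removed. By (3.2), these are bounded by
$$
\lambda^{-2+\delta}|\partial^2\Gamma^K\psi|+\lambda^{-1+\delta}q^{-1}|\bar\partial\partial\Gamma^K\psi|,
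$$
so they are negligible.

(ii) *The quadratic part of $F$, with arguments $\partial h$ and $\partial\Gamma^Ih^1$.* Applying $\Gamma^I$ to (2.8) and using (4.2) gives
$$
\|q^{-1}\Upsilon[\Gamma^Ih^1]\|\lesssim\langle t\rangle^{\eta_1(d(I)-1)}E+\varepsilon\langle t\rangle^\delta .
$$
By Lemma 2.3, therefore, on $\mathcal N$,
$$
\|q^{-1}(\partial_t\Gamma^Ih^1)^\flat\|\lesssim\langle t\rangle^{\eta_1d(I)}\big(G+\langle t\rangle^{-\eta_1}E+\varepsilon\langle t\rangle^\delta\big). \tag{4.4}
$$
By (2.5), Lemma 2.3, (3.2) and (4.4), the only part that is not negligible is bounded by $C|\partial_t\hat h||\partial\Gamma^Ih^1|$. By (3.3), its norm is at most $C\langle t\rangle^{-1}E_I$.

(iii) *The term $(\Gamma^Ih^1)^{ab}\partial_a\partial_bh$.* Put $U=(\Gamma^Ih^1)_{LL}$ and $Q=\langle t\rangle^{\eta_1/2}$. By (3.2) and (4.2), this term is negligible except for $U\partial_t^2h$ on $|r-t|\le Q$, with $t$ large. On that set, integrate inward from $r=t+Q$ and use (4.2):
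$$
\|rU\|_{L^2(\mathbb S^2)}\lesssim Q^{-\sigma/2}E_I+Q^{3/2}\big\|q^{-1}\partial_rU\big\|_{\{|r-t|\le Q\}} .
$$
Since $\partial_r=L-\partial_t$, the last norm is bounded by the right side of (4.4). Also $|\partial_t^2h|\lesssim\lambda^{-1+\delta}q^{-2}$ and $\int\mathsf wq^{-4}dr\lesssim1$. So this part is negligible too, because $\delta\ll\sigma\eta_1$.

(iv) *The terms $\partial^{\le1}\phi\,\partial^{\le1}\Gamma^I\phi$ in the equation for $h^1$, and $(\Gamma^Ih^1)^{ab}\partial_a\partial_b\phi$ in the equation for $\phi$.* By (3.3) and (4.2), their norms are at most $C\langle t\rangle^{-1}E_I$ and $C\langle t\rangle^{-1/2}E_I$ respectively.

This proves the claim. Now sum (4.3) with the weights in $E$, which decrease in time. The terms containing $G$ are absorbed by the left side. For an equivalent version of $E$,
$$
\frac d{dt}E^2\le\big(C\langle t\rangle^{-1}+C_{n,K}\langle t\rangle^{-1-\delta}\big)E^2+C_{n,K}\,\varepsilon E .
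$$
Hence $E\le C_{n,K}\,\varepsilon\langle t\rangle^{C'}$, with $C'$ independent of $n$ and $K$. Since $d(I)\le2|I|$, the inequality $\|\psi\|_{L^\infty}\lesssim\|\nabla\psi\|_{H^1}$ for decaying $\psi$ finishes the proof. ∎

### 4.2. Closing the estimates

*Proof of Theorem 3.* Let $n\ge n_0:=\lceil\max(2\Lambda/\eta,\,12k_0+16)\rceil$, and suppose that (4.1) holds. We show that it then holds at order $n+1$, with any positive number in place of $\delta_0$. The new constant will be independent of $T$, and will tend to zero with $\varepsilon$.

For $n<|I|\le k-1$, the exponent in Proposition 4.1 is at most $\eta|I|$. For $|I|\le n$, take the geometric mean of that proposition and (4.1), with weight $s=\eta/(2\Lambda)$ on the former. We obtain
$$
h\in\mathcal O_0^{k-1}(\lambda^{-1+\eta}),\qquad\phi\in\mathcal O_0^{k-1}(\lambda^{-3/2+\eta}),
$$
with constants $O(\varepsilon^s+\varepsilon)$.

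Apply Proposition 3.1 a total of $N=\lfloor n/(3k_0)\rfloor$ times. The order that remains is $k-1-Nk_0\ge n+1$. The final value of $\beta$ is $Nc\ge\eta(n+1)$, so $\mu_\beta$ vanishes up to order $n+1$. This proves the assertion.

Now take $n=n_0$ and $K=K_*$. For small data, the assertion improves $K_*$ to $K_*/2$. By the local theory, the best constant in (4.1) is continuous in $T$. So the solution is global and (4.1) holds with $T=\infty$. Induction on $n$ gives all higher orders. The induction needs no further smallness, because Proposition 4.1 allows any $K$. ∎

We can now apply §3 with $\beta=\infty$, with $k$ and $N$ arbitrarily large, and with $\eta$ arbitrarily small. Every bound $f\prec w$ of that section becomes $f\in\mathcal O(w)$. In particular,
$$
S^jh\in\mathcal O(\lambda^{-1})\ (j\le2),\qquad\phi\in\mathcal O(\lambda^{-3/2}\rho^\infty),\qquad\phi\text{ is Schwartz on }\{u\le3\}. \tag{4.5}
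$$

## 5. Asymptotics from regularity

### 5.1. Partial expansions

To each face we attach a region, a radial vector field, and a defining function:

| face $\mathrm f$ | region | $V_{\mathrm f}$ | $\varrho_{\mathrm f}$ |
|---|---|---|---|
| $\mathrm{Sf}$ | $\mathcal E$ | $S$ | $q^{-1}$ |
| $\mathrm{nFf}$ | $\mathcal Z$ | $V$ | $\rho$ |
| $\mathrm{Ff}$ | $\mathcal I$ | $S$ | $q^{-1}$ |

All polynomials below are nonzero and have roots in $\mathbb G$. A conormal function is *finite* at $\mathrm f$ if it is annihilated by a polynomial in $V_{\mathrm f}$. At $\mathrm{nFf}$, this means that it is a finite sum of terms $v^{-a}(\log v)^j\psi(u,\omega)$, with $\psi$ a symbol. At $\mathrm{Ff}$, it is a finite sum of terms $\tau^{-a}(\log\tau)^j\psi(y)$.

Let $\mathcal P^\alpha_{\mathrm f}(w)$ be the space of sums of a finite element of $\mathcal A(w)$ and a remainder in $\mathcal O(w\varrho_{\mathrm f}^\alpha)$. Let $\mathcal P^\infty_{\mathrm f}(w)$ be the intersection of these spaces. Write $\mathcal R(w)$ for the elements of $\mathcal O(w)$ on $\mathcal I$ that lie in $\mathcal P^\infty_{\mathrm{nFf}}(w)$ on $\mathcal Z\cap\mathcal I$. In the definition of $\mathcal P^\alpha_{\mathrm{Ff}}(w)$, we require in addition that both summands lie in $\mathcal R(w)$.

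We use the following facts.

- For fixed $\alpha$, these spaces are preserved by $\Gamma$, and the weights multiply under products. By Taylor's formula, a smooth function of an element of $\mathcal P^\alpha_{\mathrm f}(\lambda^{-1})$ lies in $\mathcal P^\alpha_{\mathrm f}(1)$.
- We have $\mathcal P_{\mathrm f}^\alpha(w\varrho_{\mathrm f}^s)\subset\mathcal P_{\mathrm f}^{\alpha+s}(w)$.
- The explicit coefficients of §2, including $\theta$, have expansions of all orders. So, by (2.3), if $S^jh\in\mathcal P^\alpha_{\mathrm f}(\lambda^{-1})$ for $j\le2$, then each of two derivatives $\partial$ gains a factor $q^{-1}$, and $\bar\partial$ gains $\lambda^{-1}$.
- By (2.3), elements of $\mathcal P^\infty_{\mathrm{Sf}}$ and $\mathcal P^\infty_{\mathrm{Ff}}$ are conormal.

We also use the standard test for expansions [Me96, Ch. 4]. For $\psi\in\mathcal A(w)$,
$$
\psi\in\{\text{finite}\}+\mathcal A(w\varrho_{\mathrm f}^\alpha)\iff p(V_{\mathrm f})\psi\in\mathcal A(w\varrho^\alpha_{\mathrm f})\ \text{ for some polynomial }p. \tag{5.1}
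$$
It is proved by integrating the linear factors of $p$ one at a time, and the finite part lies in $\mathcal A(w)$. By Lemma 2.1(b), a conormal element of $\mathcal P^\alpha_{\mathrm f}(w)$ passes this test.

### 5.2. Spacelike infinity

**Proposition 5.1.** *We have $h\in\mathcal P^\infty_{\mathrm{Sf}}(\lambda^{-1})$.*

*Proof.* On $\mathcal E$, the source $\Sigma$ is Schwartz, and the other terms in $\square h$ have weight $\lambda^{-2}q^{-2}$. Suppose that $S^jh\in\mathcal O(\lambda^{-1})$ for $j\le n$, where $n\ge2$. Then $S^{j}\square h\in\mathcal O(\lambda^{-2}q^{-2})$ for $j\le n-2$. By (2.3), $S^{n-1}\square h\in\mathcal O(\lambda^{-2}q^{-1})$, and then (2.1) gives $S^{n+1}h\in\mathcal O(\lambda^{-1})$. So $h$ is conormal on $\mathcal E$.

Now suppose that $h\in\mathcal P^\alpha_{\mathrm{Sf}}(\lambda^{-1})$. Then $\square h\in\mathcal P^{\alpha+1}_{\mathrm{Sf}}(\lambda^{-2}q^{-1})$. Choose $p$ such that
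$$
\square\,p(S)h=p(S+2)\square h\in\mathcal A(\lambda^{-2}q^{-2-\alpha}).
$$
The Cauchy data of $p(S)h$ are $p(r\partial_r)h$ and $p(r\partial_r+1)\partial_th$. Since the data are polyhomogeneous, we can enlarge $p$ so that these are symbols of orders $-2-\alpha$ and $-3-\alpha$.

Lemma 2.2(b), applied to all derivatives, gives $p(S)h\in\mathcal A(\lambda^{-1}q^{-1-\alpha})$. By (5.1), $h\in\mathcal P_{\mathrm{Sf}}^{\alpha+1}(\lambda^{-1})$. ∎

### 5.3. Null infinity

In this subsection, $\mathcal P^\alpha=\mathcal P^\alpha_{\mathrm{nFf}}$.

**Lemma 5.2.** *Suppose that $W\in\mathcal O(1)$ on $\mathcal Z$, that $W\in\mathcal P^\infty_{\mathrm{Sf}}(1)$ on $\mathcal Z\cap\mathcal E$, and that $\partial_uW\in\mathcal P^\alpha(q^{-1})$. Then $W\in\mathcal P^{\alpha'}(1)$ for all $\alpha'<\alpha$.*

*Proof.* Let $J=\int_0^udu'$. This operator commutes with $\partial_v$ and with rotations, and $RJ=J(R-1)$. Hence it maps $\mathcal P^\alpha(q^{-1})$ to $\mathcal P^\alpha(1)$. It remains to expand $W|_{u=0}$.

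On $u\le0$, the function $W$ is conormal. Choose polynomials with $\Pi(V)\partial_uW\in\mathcal A(q^{-1}\rho^\alpha)$ and $p(S)W\in\mathcal A(q^{-N})$. Then $W'=\Pi(V)p(S)W$ satisfies
$$
W'\in\mathcal A(q^{-N}),\qquad\partial_uW'\in\mathcal A(q^{-1}\rho^\alpha).
$$
Integrate from $u=-v^s$ to $u=0$, with $s>0$ small and $N=\alpha/s$. This gives $W'|_{u=0}\in\mathcal A(v^{-(1-s)\alpha})$. On $u=0$ we have $S=V$, so (5.1) applies to $W|_{u=0}$. ∎

**Lemma 5.3.** *Let $0\le\alpha<\alpha'<\alpha''\le\alpha+1$. Suppose that $\psi\in\mathcal P^\infty_{\mathrm{Sf}}(\lambda^{-1})$ on $\mathcal Z\cap\mathcal E$, and that*
$$
\psi\in\mathcal P^\alpha(\lambda^{-1}),\qquad S\psi\in\mathcal O(\lambda^{-1}),\qquad\square\psi\in\mathcal P^{\alpha''}(\lambda^{-2}q^{-1}).
$$
*Then $S^j\psi\in\mathcal P^{\alpha'}(\lambda^{-1})$ for $j\le2$.*

*Proof.* By (2.1),
$$
4\partial_uV(r\psi)=v(r\square\psi+r^{-1}\Delta_\omega\psi)\in\mathcal P^{\alpha''}(q^{-1}).
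$$
Lemma 5.2 gives $V(r\psi)\in\mathcal P^{\alpha'}(1)$. Integrate the finite part in $v$ explicitly, and integrate the remainder from $v=\infty$. The constant of integration is a function of $(u,\omega)$ in $\mathcal O(1)$, and is therefore finite. So $\psi\in\mathcal P^{\alpha'}(\lambda^{-1})$. For $S\psi$, use $S=2V-R$. For $S^2\psi$, use the first identity in (2.1). ∎

**Proposition 5.4.** *We have $S^jh\in\mathcal P^\infty_{\mathrm{nFf}}(\lambda^{-1})$ for $j\le2$.*

*Proof.* Suppose that $S^jh\in\mathcal P^\alpha(\lambda^{-1})$ for $j\le2$. For $\alpha=0$ this is (4.5). By (2.8) and Lemma 2.3,
$$
\partial_u(rh_{LL})\in\mathcal P^\alpha(\lambda^{-1})\subset\mathcal P^{\alpha+1}(q^{-1}).
$$
By Lemma 5.2, Proposition 5.1 and (2.9), $H^{uu}\in\mathcal P^{\alpha+1/2}(\lambda^{-1})$. Since also $H^{uu}\in\mathcal O(\lambda^{-1}\rho^{2c})$, we get $H^{uu}\in\mathcal P^\alpha(\lambda^{-1}\rho^{2c})$.

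The good terms lie in $\mathcal P^\alpha(\lambda^{-3}q^{-1})$, and $\Sigma$ vanishes to infinite order at $\mathrm{nFf}$. Thus (2.10) gives
$$
\square h-\tfrac12|\partial_t\hat h|^2du\otimes du\in\mathcal P^{\alpha+2c}(\lambda^{-2}q^{-1}).
$$
Taking angular parts, $\square\hat h\in\mathcal P^{\alpha+2c}(\lambda^{-2}q^{-1})$. By Lemma 5.3, $\partial_t\hat h\in\mathcal P^{\alpha+c}(\lambda^{-1}q^{-1})$. So $\square h\in\mathcal P^{\alpha+c}(\lambda^{-2}q^{-1})$, and Lemma 5.3 improves $\alpha$ to $\alpha+c/2$. ∎

### 5.4. Timelike infinity

A source at null infinity produces a tail at timelike infinity. The next two lemmas show that this tail has an expansion.

**Lemma 5.5.** *We have $\mathcal R(w)\cap\mathcal O(wq^{-\alpha})\subset\mathcal R(wq^{-\alpha})$.*

*Proof.* We may take $w=1$. Write the expansion as $\psi\sim\sum s^a(\log s)^j\psi_{a,j}(u,\omega)$, where $s=u/v$.

For $s\approx u^{-\alpha/N}$, the sum of the terms with $a<N$ is $O(u^{-\alpha+\delta})$ for all $\delta>0$. By linear independence, $\psi_{a,j}=O(u^{-\alpha+a\alpha/N+\delta})$. Letting $N\to\infty$ gives $\psi_{a,j}=O(u^{-\alpha+\delta})$. By interpolation, the same holds for its symbol derivatives.

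Now consider the remainder of order $\beta$. Where $s\ge u^{-\delta}$, estimate $\psi$ and the finite part separately; this loses only $u^{\beta\delta}$. Where $s\le u^{-\delta}$, use the expansion of order $\beta+\alpha/\delta$. Since $\delta$ is arbitrary, the remainder is in $\mathcal O(q^{-\alpha}\rho^\beta)$. ∎

**Lemma 5.6.** *Let $\alpha>0$, and let $F'\in\mathcal P^\alpha_{\mathrm{Ff}}(\lambda^{-2}q^{-1})$ be supported in $u\ge2$. The solution of $\square\psi=F'$ with zero data satisfies $S^j\psi\in\mathcal P_{\mathrm{Ff}}^\alpha(\lambda^{-1})$ for $j\le2$.*

*Proof.* Lemmas 2.2(a), 2.1(a) and 5.3 give $S^j\psi\in\mathcal R(\lambda^{-1})$ for $j\le2$. The same holds for any source in $\mathcal R(\lambda^{-2}q^{-1})$ supported in $u\ge2$.

Subtract from $F'$ its finite part, multiplied by $\chi(u)$. By Lemma 5.5, what is left lies in $\mathcal R(\lambda^{-2}q^{-1-\alpha})$. Subtract also the terms of relative order less than $\alpha$ in its expansion at $\mathrm{nFf}$, multiplied by $\chi(v/8u)$. This gives
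$$
F'=F_1+F_2,\qquad F_1\text{ conormal},\qquad F_2\in\mathcal O(\lambda^{-2-\alpha}q^{-1}).
$$
Let $\psi_1,\psi_2$ be the corresponding solutions. By Lemmas 2.2(c) and 2.1(a), $S^j\psi_2\in\mathcal O(\lambda^{-1}q^{-\alpha})$ for $j\le2$. The function $\psi_1$ is conormal and lies in $\mathcal R(\lambda^{-1})$. We claim that
$$
p(S)\psi_1\in\mathcal A(\lambda^{-1}q^{-\alpha})\quad\text{for some polynomial }p. \tag{5.2}
$$

First choose $p$ so that $F_3=p(S+2)F_1$ lies in $\mathcal R(\lambda^{-2}q^{-1-\alpha})$. Suppose that the leading term of $rF_3$ at $\mathrm{nFf}$ is $v^{-1-a}Q(\log v,u,\omega)$, with $a<\alpha$. Here $Q$ is a polynomial in $\log v$. Its coefficients are supported in $u\ge2$ and are $O(u^{a-\alpha-1+\delta})$, so they are integrable in $u$.

Multiplying $p(S)$ by $S+a+1$ replaces $Q$ by $\partial_{\log v}Q+\partial_u(uQ)$. This differentiates the polynomial $\int Q\,du$. After finitely many such factors, $\int Q\,du=0$, and hence $\int_0^uQ\,du'=O(u^{a-\alpha+\delta})$. Put
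$$
\psi'=\frac{\chi(v/8u)}{4r}\,\partial_v^{-1}\Big(v^{-1-a}\int_0^uQ\,du'\Big)\in\mathcal A(\lambda^{-1}q^{-\alpha}),
$$
where $\partial_v^{-1}$ is the explicit antiderivative in powers of $v$ and $\log v$.

By (2.1), $F_3-\square\psi'$ is again conormal and in $\mathcal R(\lambda^{-2}q^{-1-\alpha})$. The leading term has been removed, and the new exponents lie in $\{a+1,a+2,\dots\}$. Repeat the argument with $p(S)\psi_1-\psi'$. After finitely many steps, the source lies in $\mathcal A(\lambda^{-2-\alpha}q^{-1})$, and Lemma 2.2(c) proves (5.2).

By (5.1), $\psi_1=\psi_{\mathrm{fin}}+\mathcal A(\lambda^{-1}q^{-\alpha})$. We may assume that all terms of $\psi_{\mathrm{fin}}$ have relative order less than $(1-s)\alpha$, for some $s\in(0,1)$. It remains to show that $\psi_{\mathrm{fin}}\in\mathcal R(\lambda^{-1})$.

Choose $\Pi$ with $\Pi(V)\psi_1\in\mathcal A(\lambda^{-1}\rho^N)$. Taking a geometric mean with (5.2),
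$$
p(S)\Pi(V)\psi_1\in\mathcal A(\lambda^{-1}\rho^{sN}q^{-(1-s)\alpha}).
$$
Apply (5.1) at $\mathrm{Ff}$ with the weight $\lambda^{-1}\rho^{sN}$. By uniqueness of expansions, $\Pi(V)\psi_{\mathrm{fin}}\in\mathcal A(\lambda^{-1}\rho^{sN})$. Since $N$ is arbitrary, (5.1) at $\mathrm{nFf}$ finishes the proof. ∎

We now include oscillations. The real function $\Theta$ will be defined in the first step of the induction below. Its Lorentz derivatives will have polynomial growth in $\gamma$.

Let $\mathcal K^\alpha_a$ be the space of functions on $\mathcal I$ that are, modulo $\mathcal O(\tau^{-a-\alpha}\gamma^{-\infty})$, finite sums of terms
$$
e^{in\Phi}\tau^{-a'}(\log\tau)^j\psi(y),\qquad n\in\mathbb Z,\quad a'\in\mathbb G,\quad a'\ge a. \tag{5.3}
$$
Here $\psi$ is Schwartz, meaning that all its Lorentz derivatives are $O(\gamma^{-\infty})$. For a weight $w$ of order $a$ at $\mathrm{Ff}$, put
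$$
\mathcal B^\alpha(w)=\mathcal P^\alpha_{\mathrm{Ff}}(w)+\mathcal K^\alpha_a .
$$
These spaces are closed under $\Gamma$ and under products, and $\mathcal B^\alpha(w)\,\mathcal K^\alpha_{a'}\subset\mathcal K^\alpha_{a+a'}$. When $\alpha=0$, they do not depend on $\Theta$.

We need two elementary rules. In both, we use that $\partial_\tau$ acts on a term (5.3) as multiplication by $in$, up to terms of one order higher.

(I) *If $U\in\mathcal O(\gamma^{-\infty})$ and $\partial_\tau U\in\mathcal K^\alpha_{1+s}$ with $s>0$, then $U\in\mathcal K_0^{\alpha+s}$.* Indeed, terms with $n=0$ are integrated explicitly, and terms with $n\neq0$ by repeated integration by parts. The remainder is integrated from $\tau=\infty$. The constant of integration is a Schwartz function of $y$.

(II) *A term (5.3) with $n\ne0$ equals $\square$ of a finite sum of such terms of order at least $a'$, up to an error of arbitrarily high order.* Indeed, $\square$ acts as $-n^2$ to leading order.

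**Proposition 5.7.** *For every $\alpha\in\mathbb N$,*
$$
f\in\mathcal K_0^\alpha,\qquad\partial^jh\in\mathcal B^\alpha(\lambda^{-1}q^{-j})\quad(j\le2).
$$

*Proof.* For $\alpha=0$, this follows from (4.5) and Proposition 5.4. Assume the statement for $\alpha$. Then $A\in\mathcal K^\alpha_0$, $\nu\in\mathcal K^\alpha_3$, and $\mathrm{Err}_j\in\mathcal K^\alpha_j$. We improve the modulus, the metric, and the amplitude, in that order.

*The modulus.* By (2.11) and (I), $|A|^2\in\mathcal K^{\alpha+1}_0$.

*The metric.* The terms other than $\Sigma$ in the equation (2.7) for $h$ lie in $\mathcal B^\alpha(\lambda^{-2}q^{-2})$. By (2.12) and the previous step,
$$
\square(h-\nu)\in\mathcal B^{\alpha+1}(\lambda^{-2}q^{-1}).
$$
By (II), there is a finite sum $\nu'$ of terms (5.3), of order at least $3$, that removes the oscillating terms of this source. When $\alpha=0$ there are none, and $\nu'=0$. Then
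$$
\square\big(\chi(u)(h-\nu-\nu')\big)\in\mathcal P^{\alpha+1}_{\mathrm{Ff}}(\lambda^{-2}q^{-1}).
$$
Here the commutator with $\chi(u)$ is supported in $2\le u\le3$, and it lies in $\mathcal R(\lambda^{-2})$ by (2.1) and Proposition 5.4. Lemma 5.6 and (2.3) give
$$
\partial^j(h-\nu-\nu')\in\mathcal P^{\alpha+1}_{\mathrm{Ff}}(\lambda^{-1}q^{-j})\qquad(j\le2). \tag{5.4}
$$
Since $\mathcal K^\alpha_3\subset\mathcal K_1^{\alpha+1}$, we get $h\in\mathcal B^{\alpha+1}(\lambda^{-1})$. Hence $\kappa\in\mathcal B^{\alpha+1}(q^{-1})$.

*The phase.* When $\alpha=0$, this says that $\kappa$ is finite modulo terms of order $2$. The linear part of $\kappa$ is $-h^{ab}y_ay_b-2y_0\partial_\tau\ell$. By (3.3) and the formula for $\ell$, the function $\tau\kappa$ is bounded on each ray. So the term of order $1$ in $\kappa$ contains no logarithm. We define $\Theta$ by writing that term as $2\Theta(y)/\tau$.

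Fix $s\in(0,1]$ such that all other terms of $\kappa$ have order at least $1+s$. For any $\alpha$, multiplication by $\varpi-\partial_\tau\Phi$ then maps $\mathcal K^{\alpha'}_0$ to $\mathcal K^{\alpha'}_{1+s}$, provided that $\alpha'\le\alpha+1-s$.

*The amplitude.* By (2.11), $U=e^{-i\Phi}A$ satisfies
$$
\partial_\tau U=i(\varpi-\partial_\tau\Phi)U+\mathcal K^\alpha_2 .
$$
If $U\in\mathcal K_0^{\alpha'}$ with $\alpha'\le\alpha+1-s$, then (I) gives $U\in\mathcal K_0^{\alpha'+s}$. After finitely many steps, $A\in\mathcal K^{\alpha+1}_0$.

It follows that $f=\operatorname{Im}A-\kappa f/2\in\mathcal K_0^{\alpha+1}$ and $\nu\in\mathcal K^{\alpha+1}_3$. Together with (5.4), this is the statement for $\alpha+1$. ∎

## 6. Proofs of the main theorems

*Proof of Theorem 2.* On each ray, the functions $e^{in\Phi}\tau^{-a}(\log\tau)^j$ are asymptotically linearly independent. So the expansions of Proposition 5.7 are unique, and they define formal series for $h$ and $\phi$ that solve (2.7). All terms have order $a\ge1$ in $h$, and $a\ge3/2$ in $\phi$.

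Call a term *regular* if $a\ge3|n|/2$ and if $n$ is even (in $h$) or odd (in $\phi$). Suppose that some term is not regular, and choose one with $a$ minimal. Then $n\neq0$ if the term belongs to $h$, and $n\ne\pm1$ if it belongs to $\phi$. Compare the coefficients of $e^{in\Phi}\tau^{-a}$ in (2.7).

On the left side we get the coefficient of this term, multiplied by $-n^2$ or by $1-n^2$. No term of lower order with the same $n$ contributes, since it would not be regular either. On the right side, any contribution is a product of factors of order less than $a$, and these are regular. The right side for $h$ is even in $\phi$, and that for $\phi$ is odd, so such products are regular. Thus the right side contributes nothing. This contradiction shows that every term is regular.

Now sum, by Borel's lemma, all terms of $\phi$ and all terms of $h$ with $n\neq0$. To do so, multiply the $j$th term by $\chi(u)\chi(\tau/\tau_j)$, where $\tau_j\to\infty$ sufficiently fast, using the same $\tau_j$ for conjugate terms. The resulting amplitudes $\phi_n$ and $h_n$ satisfy (b) and (c). By (4.5) and Proposition 5.7, $\phi_0=\phi-\sum e^{in\Phi}\phi_n$ is Schwartz.

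The difference $h_0=h-\sum_{n\ne0}e^{in\Phi}h_n$ lies in $\mathcal P^\infty_{\mathrm f}(\lambda^{-1})$ at all three faces, by Propositions 5.1, 5.4 and 5.7. By (2.3), it is conormal on $\mathbb O$. By Lemma 2.1(b), all remainders in its expansions are conormal. Hence $h_0$ is polyhomogeneous. All exponents lie in $\mathbb G$, because all polynomials used in §5 have roots in $\mathbb G$.

Finally, the components of $g$ in the coordinates $z$ are $(m+h)_{\mu\nu}\partial_aX^\mu\partial_bX^\nu$. The functions $\partial_aX^\mu$ are polyhomogeneous with integer exponents, and they differ from $\delta_a^\mu$ by elements of $\mathcal A(\lambda^{-1})$. So the conclusions pass from $h$ to $g$. ∎

*Proof of Theorem 1.* Parts (a) and (b) are contained in Theorem 2.

For (c), we have $\hat g-\hat h\in\mathcal O(\lambda^{-2})$ on $\mathcal N$, and the limit exists by Step 4 of the proof of Proposition 3.1. By Theorem 2, it is a coefficient in the expansion of $\partial_tg_0$ at $\mathrm{nFf}$. It is therefore polyhomogeneous on that face.

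For (d), put $A_\infty=\lim_{\tau\to\infty}e^{-i\Phi}A$. The trace of (1.1) shows that the scalar curvature is
$$
g^{-1}(d\phi,d\phi)+2\phi^2=\tau^{-3}\big(2f^2-(\partial_\tau f)^2\big)+o(\tau^{-3}),
$$
which gives the stated formula.

Suppose that $A_\infty\equiv0$. Then $f\in\mathcal O(\tau^{-s}\gamma^{-\infty})$ for some $s>0$, so $\|\partial^{\le1}\phi(t)\|_{L^2}\to0$. Use (4.3) for $\phi$, now with a weight satisfying $1\le\mathsf w\le2$ and $-\mathsf w'\approx q^{-2}$. The term containing $\mathsf w'$ changes sign, and the same error estimates give
$$
\frac d{dt}\int\mathsf we\ge-C\langle t\rangle^{-1-\delta}\int\mathsf we .
$$
Since the energy tends to zero, it vanishes identically. Hence $\phi\equiv0$. ∎
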